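# The complex hyperbolic plane can be strictly quarter-pinched

Claude

*Autonomous unpublished manuscript*

**RÉSUMÉ.** Le plan hyperbolique complexe porte une métrique équivalente à sa métrique symétrique et mieux pincée qu'elle. Le théorème de pincement de la prépublication arXiv:1103.4460 est donc faux. Son théorème d'annulation de la torsion est vrai ; on en donne une preuve courte.

**ABSTRACT.** The complex hyperbolic plane carries a metric which is equivalent to its symmetric metric and better pinched. The pinching theorem of the preprint arXiv:1103.4460 is therefore false. Its theorem on the vanishing of torsion is true, and we give it a short proof.

## 1 Introduction

### 1.1 Negative pinching

Suitably normalized, the symmetric metric $g_0$ of $\mathbb CH^2$ has sectional curvature between $-1$ and $-\frac14$. M. Gromov [G] asked whether an equivalent metric can do better. The main result of P. Pansu's preprint [P2, Corollaire 3] asserts that it cannot: no complete simply connected manifold with $-1\le K\le\delta<-\frac14$ would be quasiisometric to $\mathbb CH^2$.

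Our aim was to simplify the proof of this statement. We give no such proof, because **the statement is false**.

**Theorem 1.** *There exist $\delta<-\frac14$, $C\ge1$ and a smooth Riemannian metric $g$ on $\mathbb CH^2$ such that*
$$C^{-1}g_0\le g\le C\,g_0\qquad\text{and}\qquad -1\le K_g\le\delta .$$

Such a metric is complete, and the identity is a quasiisometry from it to $g_0$. The improvement on $-\frac14$ is very small, and we do not determine the best $\delta$.

The metric $g$ cannot be invariant under a cocompact lattice, by L. Hernández [Her] and S.-T. Yau and F. Zheng [YZ]. Nor can it be invariant under a lattice of the Heisenberg group, by I. Belegradek and V. Kapovitch [BK]; see also [Hea]. Our construction breaks these symmetries.

### 1.2 Torsion of rank one symmetric spaces

The other result announced in the abstract of [P2] stands. Let $\Omega^{k,p}(M)$ be the space of $L^p$ $k$-forms with $L^p$ differential. The torsion $T^{k,p}(M)$ vanishes when $d\Omega^{k-1,p}(M)$ is closed in $L^p$.

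**Theorem 2** ([P2, Théorème 1]). *Let $M$ be a complex, quaternionic or octonionic hyperbolic space of dimension $m\mathfrak d$, where $m\ge2$ and $\mathfrak d=2,4,8$ respectively. Put $h=m\mathfrak d+\mathfrak d-2$. Let $1\le k\le h/2$ and $w=k-1+\min\{k-1,\mathfrak d-1\}$. If $1<p<\infty$, $h/p>w-1$ and $h/p\neq w$, then $T^{k,p}(M)=0$.*

In the notation of [P2], $h=\operatorname{tr}\alpha$, $w=\max\sigma(k-1)$ and, for $k\geq 2$, $w-1=\operatorname{suiv}\sigma(k-1)$. So this is the full statement. It is used by M. Bourdon and B. Rémy [BR], who refer to Pansu for the proof.

### 1.3 Cup-product and pinching

The argument of [P2] contains an unjustified step in §8.3, where the subalgebra property is proved. It needs the identity
$$(u_\infty\,dv_\infty)\wedge\omega_\infty=u_\infty\,(dv_\infty\wedge\omega_\infty)$$
between boundary values. These are distributions, and their products are defined by weak limits, which need not be associative.

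The phenomenon is already visible for Hölder functions. By S. Wenger and R. Young [WY], every Lipschitz loop in the sub-Riemannian Heisenberg group bounds an $\alpha$-Hölder disc when $\frac12<\alpha<\frac23$. The first two coordinates of this disc satisfy $du\wedge dv=0$. Yet $d(u^2)\wedge dv\ne0$ as soon as $\oint x^2dy\neq0$ on the loop. Nothing below depends on this diagnosis, or on any result of [P2].

## 2 Method

### 2.1 Moving the exponents

The curvature operator of
$$du^2+\sum_{i=1}^3e^{2\mu_iu}dx_i^2 \tag{1}$$
is diagonal, with sectional curvatures $-\mu_i^2$ and $-\mu_i\mu_j$ on the coordinate planes. For positive $\mu_i$, the metric is strictly quarter-pinched when $\max\mu_i<2\min\mu_i$.

In $\mathbb CH^2$, one passes from a horosphere to a parallel one by a Heisenberg dilation, whose exponents are proportional to $(1,1,2)$. We insert a small diffeomorphism between two strong dilations. This preserves the bilipschitz type, but it moves the exponents. The diffeomorphism is chosen so that their ratios do not move to first order. To second order, the relation $[X,Y]=Z$ contributes one favourable term, which can be made to dominate. The operation is then repeated at every scale.

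Moving Lyapunov exponents to second order is an idea of M. Shub and A. Wilkinson [SW] and of A. Baraviera and C. Bonatti [BB]. Composing a perturbation with a high power of a linear map appears for instance in [CS]. Here the gain must hold at every point, and not just on average. The scale by scale construction is close in spirit to the Hölder maps of [WY] and of A. Schikorra [S]. Enlarging horospheres to suppress their own curvature goes back to E. Heintze [Hei].

### 2.2 Torsion

We write down an operator $\mathcal K$, bounded on $L^p$, with $d\mathcal Kd=d$. The integration operator $B$ and the algebraic Lemma 5 are Pansu's, and are reproved here. Computing on compactly supported forms removes the need for the Künneth formula, the complex of basic forms and the Besov spaces of [P2].

### 2.3 Plan of the paper

Section 3 expands the exponents to second order. Section 4 produces a gain on average, and Section 5 turns it into a gain at every point. Theorem 1 is proved in Section 6. Section 7, which is independent of the others, proves Theorem 2.

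## 3 Exponents

### 3.1 The Heisenberg group

Until the end of Section 6, $N$ is $\mathbb R^3$ with the product
$$(x,y,z)(x',y',z')=\big(x+x',\,y+y',\,z+z'+\tfrac12(xy'-yx')\big).$$
The left-invariant fields $X=\partial_x-\frac y2\partial_z$, $Y=\partial_y+\frac x2\partial_z$, $Z=\partial_z$ preserve Lebesgue measure. They satisfy $[X,Y]=Z$, and $Z$ is central. We declare them orthonormal. The dual coframe, written as a column, is $\sigma=(dx,dy,\tau)$, where $\tau=dz-\frac12(x\,dy-y\,dx)$. For $\psi:N\to N$, define the matrix $D\psi$ by $\psi^*\sigma=D\psi\,\sigma$.

The dilations $\Delta_r=\operatorname{diag}(r,r,r^2)$ and the rotations $R_\beta$ about the $z$-axis are commuting automorphisms of $N$, with $D\Delta_r=\Delta_r$ and $DR_\beta=R_\beta$. Up to a constant factor, $\mathbb CH^2$ is $\mathbb R\times N$ with
$$g_0=dt^2+e^{2t}(dx^2+dy^2)+4e^{4t}\tau^2 .$$

We write $\|u\|_k$ for the supremum of all derivatives of $u$ of orders $0,\dots,k$ along $X,Y,Z$. We write $[u]_k$ when order $0$ is omitted.

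### 3.2 Exponents of a matrix

A $3\times3$ matrix $A$ close to the identity factors as
$$A=L\,\operatorname{diag}(e^{s_1},e^{s_2},e^{s_3})\,U\,R_\beta , \tag{2}$$
where $L$ is lower triangular unipotent and $U-1$ has nonzero entries only in positions $(1,3)$ and $(2,3)$. This follows from the inverse function theorem, since the Lie algebras of the four factors are complementary. Fix a compact neighbourhood $\mathcal U$ of the identity on which the factors are smooth functions of $A$.

We call the $s_i=s_i(A)$ the *exponents* of $A$. They are given by
$$e^{2s_1}=A_{11}^2+A_{12}^2,\qquad e^{s_1+s_2}=A_{11}A_{22}-A_{12}A_{21},\qquad e^{s_1+s_2+s_3}=\det A .$$
For $A=1+E$, this gives, up to $O(|E|^3)$,
$$\begin{aligned}
s_1&=E_{11}+\tfrac12(E_{12}^2-E_{11}^2),\\
s_2&=E_{22}-\tfrac12(E_{22}^2+E_{12}^2)-E_{12}E_{21},\\
s_3&=E_{33}-\tfrac12E_{33}^2-E_{31}E_{13}-E_{32}E_{23}.
\end{aligned}\tag{3}$$

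### 3.3 Second variation

For a smooth map $V=(a,b,c):N\to\mathbb R^3$, which we call a *field*, put $\psi_V(p)=p\cdot V(p)$. Then
$$\psi_V^*\sigma=\sigma+\big(da,\ db,\ dc+b\,dx-a\,dy+\tfrac12(b\,da-a\,db)\big). \tag{4}$$
Let $V$ and $V'=(a',b',0)$ have compact support. By (3) and (4), the exponents of $D\psi_{\varepsilon V+\varepsilon^2V'}$ are, up to $O(\varepsilon^3)$,
$$s_1=\varepsilon Xa+\varepsilon^2(q_1+Xa'),\qquad s_2=\varepsilon Yb+\varepsilon^2(q_2+Yb'),\qquad s_3=\varepsilon Zc+\varepsilon^2q_3, \tag{5}$$
where
$$\begin{aligned}
q_1&=\tfrac12(Ya)^2-\tfrac12(Xa)^2,\\
q_2&=-\tfrac12(Yb)^2-\tfrac12(Ya)^2-Ya\,Xb,\\
q_3&=\tfrac12(aZb-bZa)-\tfrac12(Zc)^2-Xc\,Za-Yc\,Zb .
\end{aligned}$$

**Definition 1.** A field $V$ is *neutral* if it has compact support and $Xa=Yb=\frac12Zc$. We then put
$$H(V)=\int(Xa)^2,\qquad P(V)=\int(Ya)^2,\qquad I(V)=\int a\,Zb .$$

For a neutral field, integration by parts gives
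$$\int Ya\,Xb=-\int a\,(XY-Z)b=H+I,$$
$$\int Xc\,Za=\int Zc\,Xa=2H,\qquad\int Yc\,Zb=\int Zc\,Yb=2H .$$
Hence $\int q_1=\frac12(P-H)$, $\int q_2=-\frac32H-\frac12P-I$ and $\int q_3=I-6H$. Therefore
$$\int(q_1-q_2)=I+H+P,\qquad\int(q_3-2q_1)=I-5H-P. \tag{6}$$

**Remark.** In the abelian group $\mathbb R^3$ the term $I$ would be absent, and the last integral could not be positive. This agrees with the optimality of the pinching of the homogeneous examples of [P1].

## 4 Role of noncommutativity

**Lemma 2.** *There is a neutral field with $I>5H+P$.*

**Proof.** From $[X,Y]=Z$ we get $XY^2=Y(XY+Z)$ and $X(YX-Z)=YX^2$. So for $f_1,f_2\in C_c^\infty(N)$, the fields
$$\begin{aligned}
V_1=(a_1,b_1,c_1)&=\big(Y^2Zf_1,\ (XY+Z)Zf_1,\ 2XY^2f_1\big),\\
V_2=(a_2,b_2,c_2)&=\big((YX-Z)Zf_2,\ X^2Zf_2,\ 2YX^2f_2\big)
\end{aligned}$$
are neutral. Take $\varphi\in C_c^\infty(\mathbb R)$ with $\int(\varphi''')^2=1$. Choose $f_1,f_2$ so that $\int f_1(x,0,z)\,dx=\varphi(z)$ and $\int f_2(0,y,z)\,dy=-\varphi'(z)$. Since $X=\partial_x$ on $\{y=0\}$ and $Y=\partial_y$ on $\{x=0\}$,
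$$\int Zb_1(x,0,z)\,dx=\varphi'''(z)=\int a_2(0,y,z)\,dy .$$

For $\mu\ge1$, the automorphism $m_\mu(x,y,z)=(\mu x,y/\mu,z)$ preserves the measure. The field $V_1^\mu=(\mu^{-1}a_1,\mu b_1,c_1)\circ m_\mu$ is neutral. It has the same $H$ and $I$ as $V_1$, and $P(V_1^\mu)=\mu^{-4}P(V_1)$.

Let $\tilde V=(\tilde a,\tilde b,\tilde c)$ be the sum of $n^2$ left translates of $V_2$ by elements $(0,y_j,0)$, with disjoint supports. These elements act on $\{x=0\}$ by translation in $y$, so $\int\tilde a(0,y,z)\,dy=n^2\varphi'''(z)$.

Put $V=\tilde V+nV_1^\mu$. As $H$ and $P$ are nonnegative quadratic forms, $(5H+P)(V)=O(n^2)$ uniformly in $\mu$. Moreover,
$$I(V)=n^2I(V_2)+n^2I(V_1)+\frac n\mu\int(a_1\circ m_\mu)\,Z\tilde b+n\mu\int\tilde a\,(Zb_1)\circ m_\mu .$$
Fix $n$ and let $\mu\to\infty$. The third term tends to $0$ by the Cauchy–Schwarz inequality. The fourth equals
$$n\int\tilde a(x/\mu,y,z)\,Zb_1(x,y/\mu,z)\,dx\,dy\,dz .$$
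The integrand is supported in a fixed compact set, so this tends to
$$n\int\tilde a(0,y,z)\,Zb_1(x,0,z)\,dx\,dy\,dz=n^3 .$$
Thus $\liminf_{\mu\to\infty}(I-5H-P)(V)\ge n^3-O(n^2)$. Take $n$ large, then $\mu$ large. ∎

**Corollary 3.** *There are compactly supported fields $V,V'$ and a function $F\in C_c^\infty(N)$ with $\int F>0$ such that the exponents of $D\psi_{\varepsilon V+\varepsilon^2V'}$ satisfy, uniformly on $N$,*
$$s_3-2\max(s_1,s_2)\ge\varepsilon^2F-O(\varepsilon^3).$$

**Proof.** Take $V$ from Lemma 2. Both integrals in (6) are positive. Choose $f\geq0$ in $C_c^\infty(N)$ with $\int f=\int(q_1-q_2)$. The function $f+q_2-q_1$ has integral zero, so it is the divergence of a compactly supported vector field:
$$f+q_2-q_1=Xu_1+Yu_2+Zu_3=X(u_1+Yu_3)-Y(Xu_3-u_2).$$
Put $a'=u_1+Yu_3$ and $b'=Xu_3-u_2$. Then $q_1+Xa'\ge q_2+Yb'$. By (5), the function $F=q_3-2(q_1+Xa')$ has the required properties. ∎

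## 5 A gain at every point

The exponents single out the horizontal form $dx$, and the factor $R_\beta$ in (2) turns it. To iterate, we must therefore allow a slowly turning frame.

**Proposition 4.** *There exist $\gamma,\eta>0$ with the following property. For every smooth $\vartheta:N\to\mathbb R$ with $[\vartheta]_1\le\eta$, there is a field $W$ with $\|W\|_4\le1$ such that:*

1. *for $0\le u\le1$, $\psi_{uW}$ is a diffeomorphism of $N$ and $D\psi_{uW}\in\mathcal U$;*
2. *at every point, the matrix $A=R_{-\vartheta\circ\psi_W}\,D\psi_W\,R_\vartheta$ lies in $\mathcal U$, and its exponents satisfy*
$$s_3\ge2\max(s_1,s_2)+\gamma .$$

**Proof.** Take $V,V',F$ from Corollary 3. Let $\Omega$ be a compact rotation-invariant set containing their supports. Write points of $N$ as $(v,z)$ with $v\in\mathbb R^2$. All constants below are independent of $\vartheta$ and of $\varepsilon,\eta\le1$.

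*Placing copies.* Let $\bar F(v)=\int F(v,z)\,dz$. As $\ell\to0$, the Riemann sums $\ell^2\sum_{k\in\ell\mathbb Z^2}\bar F(R_\beta(v-k))$ converge to $\int F>0$, uniformly in $v$ and $\beta$. Fix $\ell$ such that
$$\sum_{k\in\ell\mathbb Z^2}\bar F(R_\beta(v-k))\ge1\quad\text{for all }v,\beta. \tag{7}$$
For $\rho$ large enough, there are heights $z_k$ such that the sets $o\,\Omega$ are pairwise disjoint as $o$ ranges over
$$\Sigma=\{(k,z_k+j\rho):k\in\ell\mathbb Z^2,\ j\in\mathbb Z\}.$$
Indeed, $o\,\Omega$ meets $o'\Omega$ only if $o\in o'\Omega\Omega^{-1}$. For large $\rho$ this cannot happen for distinct $o,o'$ above the same $k$. Choose the $z_k$ one after another. Only boundedly many earlier indices constrain $z_k$, and each excludes at most an interval of bounded length modulo $\rho$. Both bounds are independent of $\rho$, so a choice is always available. Fix such a $\rho$.

For $o\in\Sigma$, let $\iota_o(p)=o\cdot R_{\vartheta(o)}p$. Put
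$$\hat V=\sum_oR_{\vartheta(o)}V\circ\iota_o^{-1},\qquad\hat V'=\sum_oR_{\vartheta(o)}V'\circ\iota_o^{-1},\qquad\hat F=\sum_oF\circ\iota_o^{-1}.$$
The map $\psi_{\varepsilon\hat V+\varepsilon^2\hat V'}$ equals $\iota_o\circ\psi_{\varepsilon V+\varepsilon^2V'}\circ\iota_o^{-1}$ near $o\,\Omega$, and is the identity outside these sets.

*Averaging along vertical lines.* Put $\hat c(v,z)=\int_0^\rho(1-u/\rho)\hat F(v,z+u)\,du$. Integrating by parts,
$$(\hat F+Z\hat c)(v,z)=\frac1\rho\int_0^\rho\hat F(v,z+u)\,du .$$
Only boundedly many sets $o\,\Omega$ meet this segment, and these $o$ lie at bounded distance from $p=(v,z)$. Replacing every $\vartheta(o)$ by $\vartheta(p)$ therefore changes the integral by $O(\eta)$. After this replacement, the sum over $j$ unfolds the integral into a sum of the form (7). Hence
$$\hat F+Z\hat c\ge1/\rho-O(\eta).$$

*Conclusion.* Put $W=\varepsilon\hat V+\varepsilon^2\hat V'+\varepsilon^2(0,0,\hat c)$. Then $\|W\|_4=O(\varepsilon)$, since each copy is rotated by a constant angle and $X,Y,Z$ commute with vertical translations. For small $\varepsilon$, we get $D\psi_{uW}\in\mathcal U$. The metric pulled back by $\psi_{uW}$ is then complete, so $\psi_{uW}$ is a covering of $N$, hence a diffeomorphism.

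At a point $p$, let $\beta=\vartheta(o)$ if $p\in o\,\Omega$, and $\beta=\vartheta(p)$ if there is no such $o$. Put $A^0=R_{-\beta}D\psi_W(p)R_\beta$, so that $A(p)=A^0+O(\eta)$. By (4), the term $\hat c$ only adds $\varepsilon^2(X\hat c,Y\hat c,Z\hat c)$ to the last row of $D\psi_W$. It thus leaves $s_1(A^0)$ and $s_2(A^0)$ unchanged, and adds $\varepsilon^2Z\hat c+O(\varepsilon^3)$ to $s_3(A^0)$. By Corollary 3, the exponents of $A$ satisfy
$$s_3-2\max(s_1,s_2)\ge\varepsilon^2(\hat F+Z\hat c)-O(\varepsilon^3+\eta)\ge\varepsilon^2/\rho-O(\varepsilon^3+\eta).$$
Take $\eta=\varepsilon^3$, $\varepsilon$ small and $\gamma=\varepsilon^2/(2\rho)$. ∎

## 6 Construction of the metric

The numbers $\gamma,\eta$ are now fixed. Let $r\in(0,\eta)$ be small, and put
$$\Delta=\Delta_r,\qquad T=2\log(1/r),\qquad\Theta=\operatorname{diag}(1,\sqrt r,1),\qquad\alpha=\operatorname{diag}(1,1,2-\gamma/T).$$
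Constants in $O(\cdot)$ are independent of $r$, of the point and of the index $n$ below. Constants in $O_r(\cdot)$ may depend on $r$ only.

### 6.1 Iteration

We construct functions $\vartheta_n$ with $[\vartheta_n]_3\le1$, starting from $\vartheta_0=0$. Given $\vartheta_n$, the function $\vartheta=\vartheta_n\circ\Delta$ satisfies $[\vartheta]_3\le r<\eta$. Proposition 4 provides a field $W_n$ and a matrix function $A$. Factor $A$ as in (2), and put
$$G_n=\Delta\circ\psi_{W_n}\circ\Delta,\qquad\vartheta_{n+1}=(\vartheta-\beta)\circ\Delta .$$
Since $\|W_n\|_4\le1$ and $[\vartheta]_3\le1$, the norms $\|\cdot\|_3$ of $A,L,s_i,U,\beta$ are $O(1)$. So $[\vartheta_{n+1}]_3=O(r)$, and the induction continues if $r$ is small.

Consider the coframes $\omega_n=\Theta R_{-\vartheta_n}\sigma$. By the definition of $A$, we have $\psi_{W_n}^*(R_{-\vartheta}\sigma)=AR_{-\vartheta}\sigma$. Hence
$$G_n^*\omega_n=\Theta\Delta\,L\operatorname{diag}(e^{s_1},e^{s_2},e^{s_3})\,U\,\Delta\Theta^{-1}\,\omega_{n+1},$$
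where, from now on, $L,s_i,U$ are evaluated at $\Delta p$. We rewrite this as
$$G_n^*\omega_n=L_n\,e^{-T\alpha+S_n}\,U_n\,\omega_{n+1}, \tag{8}$$
with
$$S_n=\operatorname{diag}(s_1,s_2,s_3-\gamma),\qquad L_n=(\Theta\Delta)L(\Theta\Delta)^{-1},\qquad U_n=(\Theta\Delta^{-1})U(\Theta\Delta^{-1})^{-1}.$$
As $\Theta\Delta=\operatorname{diag}(r,r^{3/2},r^2)$ and $\Theta\Delta^{-1}=\operatorname{diag}(r^{-1},r^{-1/2},r^{-2})$, the shapes of $L$ and $U$ give
$$L_n=1+O(\sqrt r),\qquad U_n=1+O(r). \tag{9}$$

### 6.2 Slabs

Fix a smooth nondecreasing function $\chi$, equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. On $[0,T]\times N$, put
$$\begin{aligned}
\Lambda&=(t-T)\alpha+\big(1-\chi(t/T)\big)S_n,\\
E&=1+\chi(1-t)\,e^{t\alpha}(L_n-1)e^{-t\alpha}+\chi(t-T+1)\,e^{(t-T)\alpha}(U_n^{-1}-1)e^{(T-t)\alpha},\\
\zeta&=E\,e^{\Lambda}\,U_n\,\omega_{n+1}.
\end{aligned}$$
The exponentials in $E$ are $O(1)$ wherever their cutoffs are nonzero. By (9), $E-1$ and its first two $t$-derivatives are $O(\sqrt r)$. In particular, $\zeta$ is a coframe on each slice. By (8),
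$$\zeta=e^{t\alpha}G_n^*\omega_n\ \text{ near }t=0,\qquad\zeta=e^{(t-T)\alpha}\omega_{n+1}\ \text{ near }t=T. \tag{10}$$

Write
$$\partial_t\Lambda=\alpha-T^{-1}\chi'(t/T)S_n=\operatorname{diag}(\lambda_1,\lambda_2,\lambda_3).$$
Then $(\lambda_1,\lambda_2,\lambda_3)=(1,1,2)+O(1/T)$ and $\partial_t\lambda_i=O(T^{-2})$. For $i=1,2$, Proposition 4 gives
$$2\lambda_i-\lambda_3=\frac\gamma T+\frac{\chi'(t/T)}T\,(s_3-\gamma-2s_i)\ge\frac\gamma T .$$
For small $r$, the ratios $\mu_i=\lambda_i/\lambda_3$ therefore satisfy
$$\frac12+\frac\gamma{5T}\le\mu_i\le1\qquad(i=1,2,3). \tag{11}$$

Given a constant $\kappa\ge1$, equip the slab with the metric
$$g^{(n)}=\lambda_3^2\,dt^2+\kappa^2\sum_{i=1}^3(\zeta^i)^2 .$$

### 6.3 Curvature

Use the orthonormal coframe $e^0=\lambda_3\,dt$, $e^i=\kappa\zeta^i$. If $d_N$ denotes the differential along $N$, then
$$de^0=d_N\lambda_3\wedge dt,\qquad de^i=\sum_jb_{ij}\,e^0\wedge e^j+\kappa\,d_N\zeta^i,$$
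where $b=\lambda_3^{-1}(\partial_tE+E\,\partial_t\Lambda)E^{-1}$. Since $\sqrt r=e^{-T/4}=O(T^{-2})$,
$$b=\operatorname{diag}(\mu_1,\mu_2,\mu_3)+O(T^{-2}),\qquad\partial_tb=O(T^{-2}).$$

The function $\lambda_3$, the matrix of $\zeta$ relative to $\sigma$, and its inverse are $O_r(1)$. So are their derivatives up to order three along $\partial_t,X,Y,Z$. It follows that, in the basis $e^i\wedge e^j$, the coefficients of $de^0$ and of $\kappa\,d_N\zeta^i$ are $O_r(1/\kappa)$, together with their first derivatives along the dual frame. The derivatives of $b$ along the three frame vectors tangent to $N$ are $O_r(1/\kappa)$ as well.

In an orthonormal frame, the components of the curvature tensor are universal polynomials in the structure functions and their first derivatives. Choose $\kappa$ large in terms of $r$. At each point, these components then differ by $O(T^{-2})$ from those of the metric (1), with the $\mu_i$ frozen at that point. By (11),
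$$-1-O(T^{-2})\le K_{g^{(n)}}\le-\frac14-\frac\gamma{5T}+O(T^{-2}).$$
Fix $r$ small enough, and then $\kappa$. We obtain constants $k_1,k_2$, independent of $n$, such that
$$-k_2\le K_{g^{(n)}}\le-k_1<0,\qquad k_2<4k_1. \tag{12}$$

### 6.4 Proof of Theorem 1

The map $\Phi(t,p)=(t+T,\Delta^2p)$ is an isometry of $g_0$. It preserves the frame $\mathcal F=(\partial_t,e^{-t}X,e^{-t}Y,e^{-2t}Z)$. Define a diffeomorphism of $[0,T]\times N$ by
$$J_n(t,p)=\big(t,\ \Delta\,\psi_{(1-\chi(t))W_n}(\Delta p)\big).$$
It equals $(t,G_np)$ near $t=0$ and $(t,\Delta^2p)$ near $t=T$.

Transport $g^{(n)}$ to $[nT,(n+1)T]\times N$ by $\Phi^n\circ J_n$. By (10), on both sides of a level $t=nT$ with $n\geq1$, the transported orthonormal coframe is
$$(2-\gamma/T)\,dt,\qquad\kappa\,e^{(t-nT)\alpha}(\Delta^{-2n})^*\omega_n .$$
So the pieces form a smooth metric $g_+$ on $[0,\infty)\times N$, which satisfies (12).

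Formula (4) remains valid when the field depends on $t$. With Proposition 4, it shows that the matrix of $dJ_n$ in the frame $(\partial_t,X,Y,Z)$, its inverse, and their derivatives up to order three are bounded independently of $n$. The same holds for the matrix of $g^{(n)}$. Since $\Phi$ preserves $\mathcal F$, we conclude that $C^{-1}g_0\le g_+\le Cg_0$ for some $C$. Moreover, the coefficients of $g_+$ in $\mathcal F$ have bounded derivatives along $\mathcal F$ up to order three.

The metrics $(\Phi^j)^*g_+$ are defined on $[-jT,\infty)\times N$ and obey the same bounds. By the Arzelà–Ascoli theorem, a subsequence converges in $C^2_{\rm loc}$ to a $C^2$ metric on $\mathbb R\times N$. This limit is equivalent to $g_0$ and satisfies (12).

Smooth metrics are dense in the strong (Whitney) $C^2$ topology, and the inequality $k_2<4k_1$ is strict. So there is a smooth metric with the same two properties, for slightly different constants. Multiplying it by $k_2$ gives $-1\le K\le-k_1/k_2<-\frac14$. ∎

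## 7 Vanishing of torsion

### 7.1 Weights

Let $M$ be as in Theorem 2. We use its standard description as a solvable group $G=\mathbb R\ltimes N$, with left-invariant metric $dt^2+e^{2t}g_{\mathfrak n_1}+e^{4t}g_{\mathfrak n_2}$. Here $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$, $\dim\mathfrak n_1=\mathfrak d(m-1)$ and $\dim\mathfrak n_2=\mathfrak d-1$. The Lie algebra differential $d_0$ vanishes on $\mathfrak n_1^*$. It sends each nonzero element of $\mathfrak n_2^*$ to a symplectic form on $\mathfrak n_1$.

Give $\mathfrak n_i^*$ weight $i$. The largest weight in degree $k-1$ is $w$. If a differential form $\phi$ on $N$ has pure weight, then $d_N\phi$ is the sum of $d_0\phi$, which has the same weight, and of terms of higher weight.

**Lemma 5.** *If $2\le k\le h/2$, then $d_0$ is injective on the weight $w$ part of $\Lambda^{k-1}\mathfrak n^*$.*

**Proof.** Let $(\tau_i)$ be a basis of $\mathfrak n_2^*$, and let $\iota_i$ be the contractions with the dual basis. Suppose $\phi$ has weight $w$ and $d_0\phi=\sum_id_0\tau_i\wedge\iota_i\phi=0$.

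If $k\le\mathfrak d$, then $\phi\in\Lambda^{k-1}\mathfrak n_2^*$. The $d_0\tau_i$ are linearly independent in $\Lambda^2\mathfrak n_1^*$. So every $\iota_i\phi$ vanishes, and $\phi=0$.

If $k>\mathfrak d$, then $\phi=u\wedge\tau_1\wedge\dots\wedge\tau_{\mathfrak d-1}$ with $u\in\Lambda^{k-\mathfrak d}\mathfrak n_1^*$, and $d_0\tau_1\wedge u=0$. The condition $k\le h/2$ reads $k-\mathfrak d\le\frac12\dim\mathfrak n_1-1$. In these degrees, multiplication by a symplectic form is injective (linear Lefschetz theorem). So $u=0$. ∎

### 7.2 Proof of Theorem 2

Split $(k-1)$-forms on $N$ as $\phi=\phi_++\phi_-$, according to whether the weight is greater or less than $h/p$. No weight equals $h/p$. If $h/p>w$, then $\phi_+=0$. Otherwise $\phi_+$ is the component of weight $w$.

A family $(\phi_t)$ of forms of weight $v$ defines a form on $M$. Its $L^p$ norm is the $L^p(dt)$ norm of $e^{(h/p-v)t}\|\phi_t\|_{L^p(N)}$. By Young's convolution inequality, the operator
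$$(B\omega)_t=\int_{-\infty}^t(\iota_{\partial_t}\omega)_{s,+}\,ds-\int_t^{\infty}(\iota_{\partial_t}\omega)_{s,-}\,ds$$
is therefore bounded from $L^p$ $k$-forms to $L^p$ $(k-1)$-forms.

Let $\beta=\beta_t+dt\wedge\nu_t$ be a smooth compactly supported $(k-1)$-form. Put $e_t=\int_t^\infty\nu_s\,ds$ and $\phi=(d_N\int_{\mathbb R}\nu_s\,ds)_+$. Since $\iota_{\partial_t}d\beta=\partial_t\beta_t-d_N\nu_t$,
$$Bd\beta=\beta_t+d_Ne_t-\phi=\beta+de-\phi,\qquad\text{hence}\qquad(1-dB)\,d\beta=d\phi .$$

If $h/p>w$, put $\Pi=0$. Otherwise, define $\Pi$ on the weight $w$ part of $\Lambda^k\mathfrak n^*$ to be a left inverse of $d_0$, given by Lemma 5. Extend it by zero on the other weights and on multiples of $dt$. As $\Pi$ preserves weights, it is a left-invariant bundle map on $G$. In both cases $\Pi\,d\phi=\phi$. Therefore
$$d\beta=dQ\,d\beta,\qquad Q=B+\Pi-\Pi dB .$$

It remains to recover the derivative lost in $\Pi dB$. Let $f$ be a smooth compactly supported probability density on the Lie algebra of $G$, and let $\mathcal R_g$ denote right translation. Put
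$$\mathcal S\omega=\int f(v)\,\mathcal R_{\exp v}^*\omega\,dv,\qquad\mathcal T\omega=-\int f(v)\int_0^1\mathcal R_{\exp sv}^*\,\iota_v\omega\,ds\,dv .$$
Right translations by elements of a compact set are uniformly bilipschitz, so $\mathcal S$ and $\mathcal T$ are bounded on $L^p$. Clearly $\mathcal Sd=d\mathcal S$, and Cartan's formula gives $1-\mathcal S=d\mathcal T+\mathcal Td$.

Since $\exp$ is a diffeomorphism, in a left-invariant coframe we have $\mathcal S\omega(x)=\int\Psi(g)\,\omega(xg)\,dg$, where $\Psi$ is a smooth compactly supported matrix function. A left-invariant derivative of $\omega$, evaluated at $xg$, is a derivative in $g$. It can be moved onto $\Psi$ by integration by parts. So $\mathcal S\Pi d$ is bounded on $L^p$, and hence so is $\mathcal K=\mathcal SQ+\mathcal T$. Finally,
$$d\beta=\mathcal S\,d\beta+d\mathcal T\,d\beta=d\mathcal K\,d\beta .$$

By continuity, $\omega=d\mathcal K\omega$ in the sense of distributions for every $\omega$ in the $L^p$ closure of $dC_c^\infty$. This closure is thus contained in $d\Omega^{k-1,p}(M)$. It also contains $d\Omega^{k-1,p}(M)$, because smooth compactly supported forms are dense in $\Omega^{k-1,p}$ on a complete manifold. So $d\Omega^{k-1,p}(M)$ is closed. ∎

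## References

[BB] A. Baraviera, C. Bonatti, *Removing zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 23 (2003).

[BK] I. Belegradek, V. Kapovitch, *Pinching estimates for negatively curved manifolds with nilpotent fundamental groups*, Geom. Funct. Anal. 15 (2005).

[BR] M. Bourdon, B. Rémy, *De Rham $L^p$-cohomology for higher rank spaces and groups: critical exponents and rigidity*, arXiv:2312.14025.

[CS] P. Carrasco, R. Saghin, *Extended flexibility of Lyapunov exponents for Anosov diffeomorphisms*, arXiv:2101.07089.

[G] M. Gromov, *Asymptotic invariants of infinite groups*, London Math. Soc. Lecture Note Ser. 182 (1993).

[Hea] B. B. Healy, *Pinched curvature in Heintze groups of Carnot-type*, arXiv:2002.04594.

[Hei] E. Heintze, *On homogeneous manifolds of negative curvature*, Math. Ann. 211 (1974).

[Her] L. Hernández, *Kähler manifolds and 1/4-pinching*, Duke Math. J. 62 (1991).

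[P1] P. Pansu, *Cohomologie $L^p$ et pincement*, Comment. Math. Helv. 83 (2008).

[P2] P. Pansu, *Pincement du plan hyperbolique complexe*, arXiv:1103.4460.

[S] A. Schikorra, *Hölder maps under Pfaffian constraints*, arXiv:2607.03667.

[SW] M. Shub, A. Wilkinson, *Pathological foliations and removable zero exponents*, Invent. Math. 139 (2000).

[WY] S. Wenger, R. Young, *Constructing Hölder maps to Carnot groups*, arXiv:1810.02700.

[YZ] S.-T. Yau, F. Zheng, *Negatively 1/4-pinched Riemannian metric on a compact Kähler manifold*, Invent. Math. 103 (1991).

Keywords: negative curvature, pinching, complex hyperbolic plane, Heisenberg group, $L^p$-cohomology.

Mathematics Subject Classification: 53C20, 53C35, 43A80, 58A14.
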